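# Approximating Random-Walk Distributions in Directed Graph Streams via Layered Sketch-Power Iterations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The distribution of a random walk after $L$ steps is the result of $L$ power iterations, and on a streamed graph each iteration costs one pass. We show that all of these iterations can be run on a few stored sketches. For every $n$-vertex directed graph, our algorithm approximates the distributions at all times $t\le L$ to $\ell_1$ error $\varepsilon$. It uses $O(\log^3 N)$ passes and $\tilde O(n/\varepsilon^2)$ space, where $N=nL/\varepsilon$. To our knowledge, the best previous bound in this much space was $L$ passes. The result answers Panigrahy's questions on the distribution of a streamed walk and on its most likely vertices. It also samples the endpoint of a walk of any length. We further prove that a polynomial dependence on $1/\varepsilon$ is unavoidable.

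## 1. Introduction

Random walks are a basic tool for analyzing large graphs, and their streaming complexity has been studied since the work of Das Sarma, Gollapudi, and Panigrahy [9]. They simulated an $L$-step walk on a directed graph with $\tilde O(n)$ space and $\tilde O(\sqrt L)$ passes. Jin [11] determined the one-pass complexity. Chen et al. [6] showed that $\tilde\Theta(n\sqrt L)$ space is necessary and sufficient in two passes. Random-order streams and dense graphs are treated in [12, 10].

Applications such as PageRank need the *distribution* of the walk, about which one trajectory says little. In Problem 22 of the list of open problems in sublinear algorithms [16], Panigrahy asked three questions:

1. Can a walk be simulated in $\tilde O(n)$ space with polylogarithmically many passes?
2. What is the streaming complexity of approximating the distribution after $L$ steps?
3. What is the complexity of finding the approximately most likely vertices?

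The method of [9] estimates each probability $p$ within $\sqrt{\rho p}+\rho$, and its space bounds are at least $\rho^{-1}\sqrt L$. Constant $\ell_1$ error calls for $\rho=O(1/n)$, and hence for space $n\sqrt L$. In $\tilde O(n)$ space, we know of no earlier algorithm for directed graphs that improves on the power iteration $p_{t+1}=P^Tp_t$, which takes $L$ passes.

Chang and Yang [5] met a similar obstacle in low-rank approximation. Their *sketch-power iteration* stores a sketch of the matrix and powers the sketch, so that the iterations need no further access to the data. We carry this idea over to Markov chains. A single oblivious sketch cannot work here: already for $L=1$, a sparse sketch of a dense graph misses most of a typical row. The sketch has to be refined where the walk spreads out. Those places depend on the iterates, which in turn depend on the sketch.

We break this circle by cutting the iterate into $O(\log N)$ horizontal layers and giving each layer its own sketch. Schematically, we perform
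$$
\text{next iterate}=\sum_i(\text{sketch } i)^T(\text{layer } i\text{ of the current iterate}).
$$
The sketches are drawn from the highest layer down. The main estimate says that refining a layer barely changes that layer or those above it. Each sketch can therefore be tuned to an iterate computed before it is drawn.

The resulting algorithm answers the second and third questions with polylogarithmically many passes and, for constant error, nearly optimal space. It answers the first when only the endpoint of the walk is wanted, with no restriction on $L$.

Sect. 2 describes the method, and Sect. 3 states the guarantees, which are proved in Sect. 4. Sect. 5 discusses related approaches, and Sect. 6 concludes. The preprocessing lemmas are proved in Appendix A, and Appendix B treats finite precision.

*Notation.* The input is a directed multigraph on $[n]$, $n\ge2$, with $n^{O(1)}$ edges and no vertex of out-degree zero. Its edges arrive in arbitrary order in each pass. Its transition matrix is $P$, the initial distribution $p_0$ is given, and $p_t=(P^T)^tp_0$.

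We assume $0<\varepsilon\le1/2$ and put $N=nL/\varepsilon$. A word has $O(\log N)$ bits. Both $\tilde O$ and $\lesssim$ hide factors $(\log N)^{O(1)}$ that do not depend on the parameters $\delta,K$ below. "With high probability" means with probability $1-N^{-c}$ for any desired constant $c$. Products and functions of vectors are taken entrywise. For a weight vector $l$, we write $\|x\|_l^2=\sum_ul(u)x(u)^2$ and $\|x\|_{1,l}=\sum_ul(u)|x(u)|$.

## 2. Layered Sketch-Power Iteration

We first put the power iteration in a balanced form and describe one sketch. We then define the layered iteration and count its cost. The three lemmas of this section adapt standard tools for directed Laplacians [7, 8].

### 2.1. Power iteration in density form

**Lemma 2.1.** *With $O(\log^3N)$ passes and $\tilde O(n)$ words one can, with high probability, reweight the stream and append $2n$ edges so that the following holds.*

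*The result is a matrix $F\ge0$ on $V=[n]\cup\{\star\}$ with edge weights at least $N^{-O(1)}$. Its row sums and its column sums both equal a known probability vector $\pi$. The chain $\bar P=\operatorname{diag}(\pi)^{-1}F$ satisfies $\|(\bar P^T)^tp_0-p_t\|_1\le\varepsilon/2$ for all $t\le L$.*

In the description and analysis of the iteration, $P$ and $p_t$ refer to this balanced chain. In terms of the density $g_t=p_t/\pi$, the power iteration reads
$$\pi g_{t+1}=F^Tg_t .$$

### 2.2. Sketches of the flow

View $F$ as a weighted bipartite graph on two copies of $V$. For a function $x$ on the left copy and $y$ on the right copy, define
$$\mathcal E(x,y)=\sum_{u,v}F(u,v)\,(x(u)-y(v))^2 .$$
We partition the edges into *pieces*, so that $F=\sum_\alpha F_\alpha$. Let $l_\alpha$ and $r_\alpha$ be the row and column sums of $F_\alpha$, and put
$$\operatorname{Var}_\alpha(x,y)=\min_{c\in\mathbb R}\big(\|x-c\|_{l_\alpha}^2+\|y-c\|_{r_\alpha}^2\big).$$

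The next two lemmas hold for any streamed matrix $F\ge0$ with $N^{O(1)}$ edges and weights in $[N^{-O(1)},N^{O(1)}]$.

**Lemma 2.2.** *With $O(\log N)$ passes and $\tilde O(n)$ words one can, with high probability, compute a partition into pieces and all vectors $l_\alpha,r_\alpha$. The piece of an edge can be read off from the stored data, and each vertex lies in $O(\log N)$ pieces. For some $\Lambda=O(\log^3N)$,*
$$\sum_\alpha\operatorname{Var}_\alpha(x,y)\le\Lambda\,\mathcal E(x,y)\qquad\text{for all }x,y. \tag{2.1}$$

Fix $\delta\in(0,1)$, let $k=C\delta^{-2}\log N$ for a large constant $C$, and let $K\ge0$. Given weights $c_\alpha(u)\ge0$, keep each edge $e=(u,v)$ of piece $\alpha$ independently with probability
$$\rho_e=\min\Big\{1,\ kF_e\Big(\frac1{l_\alpha(u)}+\frac1{r_\alpha(v)}\Big)+KF_e\,c_\alpha(u)\Big\}. \tag{2.2}$$
A kept edge receives weight $F_e/\rho_e$. Call the resulting matrices $\hat F_\alpha$.

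**Lemma 2.3.** *With high probability, rescaling each $\hat F_\alpha$ and adding a rank-one matrix gives $Q_\alpha\ge0$ with row sums $l_\alpha$ and column sums $r_\alpha$, such that for all $x,y$,*
$$|x^T(Q_\alpha-F_\alpha)y|\le\delta\|x\|_{l_\alpha}\|y\|_{r_\alpha}, \tag{2.3}$$
$$|x^T(Q_\alpha-\hat F_\alpha)y|\le\delta\|x\|_{1,l_\alpha}\|y\|_\infty . \tag{2.4}$$

We call $Q=(Q_\alpha)$ a *sketch*. Since $Q_\alpha$ and $F_\alpha$ have the same marginals, $x$ and $y$ may each be shifted by a constant in (2.3). Nonnegativity also gives
$$|x^T(Q_\alpha-F_\alpha)y|\le2\|x\|_{1,l_\alpha}\|y\|_\infty . \tag{2.5}$$

### 2.3. The layered iteration

Choose $I=O(\log N)$ with $M:=2^I\ge\max_u1/\pi(u)$. For $1\le i\le I$ let
$$\theta_i=2^{I-i},\qquad\sigma_i(w)=\min\{\max\{w-\theta_i,0\},\theta_i\}.$$
Thus $\sigma_i(w)$ is the length of $[0,w]\cap(\theta_i,2\theta_i]$, and these intervals tile $(1,M]$.

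There are $I+1$ stages. Stage $j$ uses sketches $Q^0,\dots,Q^j$ and produces a sequence $g^j_0,\dots,g^j_L$, starting from $g^j_0=p_0/\pi$. Let $m^j_{\alpha,t}$ be the $l_\alpha$-weighted mean of $g^j_t$, and let $w^j_{\alpha,t}=g^j_t-m^j_{\alpha,t}$. The iteration is
$$
\boxed{\ \pi g^j_{t+1}=\sum_\alpha\Big[(Q^0_\alpha)^Tg^j_t+\sum_{i=1}^jz^i_{\alpha,t}\,(Q^i_\alpha-Q^0_\alpha)^T\sigma_i(w^j_{\alpha,t})\Big]\ } \tag{2.6}
$$

The switch $z^i_{\alpha,t}\in\{0,1\}$ is determined by stage $i-1$ and is never changed afterwards. We set it by comparing $m^{i-1}_{\alpha,t}$ with $\frac32\theta_i$. The analysis uses only that
$$z^i_{\alpha,t}=1\ \text{ if }m^{i-1}_{\alpha,t}\le\theta_i,\qquad z^i_{\alpha,t}=0\ \text{ if }m^{i-1}_{\alpha,t}>2\theta_i. \tag{2.7}$$
The sketch $Q^0$ is drawn with $c=0$. For $i\ge1$, the sketch $Q^i$ is drawn with
$$c^i_\alpha(u)=\sum_{t<L}z^i_{\alpha,t}\,\sigma_i\big(w^{i-1}_{\alpha,t}(u)\big). \tag{2.8}$$

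#### 2.3.1. Intuition

Where the density is nearly constant on a piece, the spectral guarantee (2.3) is enough. The difficult places are spikes, where the density is far above the mean of its piece.

A spike gets smoothed as it moves, and the total amount of smoothing is bounded. As a result, the mass of all spikes, summed over all $L$ steps, is only polylogarithmic. We can afford to sample their outgoing edges at rate $K\approx n/\varepsilon^2$, which is the purpose of (2.8). Resampling the spikes of height $\theta_i$ changes the iterate on a scale much smaller than $\theta_i$, so those spikes essentially stay where they were.

### 2.4. The algorithm and its cost

**Algorithm 1.**

1. Compute $F$ and $\pi$ by Lemma 2.1, and the pieces by Lemma 2.2.
2. Draw $Q^0$ in one pass.
3. For $i=1,\dots,I$:
   - Without reading the stream, run stages $0,\dots,i-1$ in lockstep for $L$ steps and accumulate $c^i$.
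   - Draw $Q^i$ in one pass.
4. Run all stages in lockstep. For each requested $t\le L$, output $q_t=\pi g^I_t$, with the mass of $\star$ moved to an arbitrary vertex.

The lockstep simulation holds only the current vector of each stage. The switches at time $t$ are recomputed from these vectors, so nothing of size $L$ is stored. The sketch parameters are
$$H=2\Lambda(3+\ln(ML))^2,\qquad\delta=\varepsilon/(\log N)^{C},\qquad K=CH(n+\log N)/\delta^2, \tag{2.9}$$
with $C$ a large constant. In particular $(I+1)\delta\Lambda\le1/2$.

## 3. Error Bounds

This section states the main guarantee and a limitation on all algorithms. Here $p_t$ refers to the input graph.

### 3.1. Error bound for the distribution

**Theorem 3.1.** *Algorithm 1 uses $O(\log^3N)$ passes, $\tilde O(n/\varepsilon^2)$ words, and $N^{O(1)}$ time. With high probability its outputs are probability vectors satisfying*
$$\|q_t-p_t\|_1\le\varepsilon\qquad\text{for all }0\le t\le L.$$

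**Corollary 3.2.** *Within the same resources one can:*

1. *sample the endpoint of an $L$-step walk to total variation error $\varepsilon$;*
2. *find, for every $s$, a set of $s$ vertices whose probability under $p_L$ is within $\varepsilon$ of the largest possible.*

*Proof.* For the first claim, sample from $q_L$. For the second, let $S$ consist of the $s$ largest entries of $q_L$. For any $S'$ of size $s$ we have $q_L(S')\le q_L(S)$, and so $p_L(S')-p_L(S)\le\|p_L-q_L\|_1$. ∎

**On the space.** For constant $\varepsilon<1/4$, holding the answer already requires $\Omega(n)$ bits when $L=1$. Indeed, there are $2^{\Omega(n)}$ out-neighborhoods whose uniform distributions are pairwise at $\ell_1$ distance at least $1/2$.

**Comparison with earlier bounds.** For constant $\varepsilon$ the bounds are as follows.

| Method | Output | Passes | Space |
|---|---|---|---|
| Power iteration | distribution | $L$ | $O(n)$ |
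| [9] | distribution | $\tilde O(\sqrt L)$ or more | $n\sqrt L$ or more |
| [9] | one walk | $\tilde O(\sqrt L)$ | $\tilde O(n)$ |
| [6] | one walk | $2$ | $\tilde O(n\sqrt L)$ |
| Theorem 3.1 | all distributions up to time $L$ | $O(\log^3(nL))$ | $\tilde O(n)$ |

### 3.2. Dependence on the accuracy

Linear systems can be solved at a cost logarithmic in $1/\varepsilon$ (see Appendix A). Powers of a directed chain cannot be computed so cheaply.

**Proposition 3.3.** *Let $n=4m+1$, $L=m+2$, and $\varepsilon<1/(2m^3)$. Suppose an algorithm with $p$ passes and $S$ bits approximates $p_L$ to $\ell_1$ error $\varepsilon$ with probability $2/3$. Then $pS=\Omega(n^2)$.*

## 4. Analysis of the Bounds

Sect. 4.1 collects the tools. Sect. 4.2 reduces the error deterministically to $I$ sums of independent random variables, and Sect. 4.3 bounds these sums. Throughout, we assume the conclusions of Lemmas 2.1–2.3. A statement about stage $j$ needs them only for $Q^0,\dots,Q^j$.

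For a sequence $h=(h_t)$ of vectors, define the seminorm $|h|_{\mathcal E}$ by
$$|h|_{\mathcal E}^2=\sum_t\mathcal E(h_t,h_{t+1}).$$

### 4.1. Technical lemmas

**Lemma 4.1 (Bernstein inequality [19]).** *Let $X_e$ be independent, centered $d_1\times d_2$ matrices with $\|X_e\|\le R$. Suppose that $\sum\mathbb EX_eX_e^T$ and $\sum\mathbb EX_e^TX_e$ have norm at most $v$. Then*
$$\mathbb P\Big(\Big\|\sum X_e\Big\|\ge s\Big)\le(d_1+d_2)\exp\Big(-\frac{s^2}{2v+2Rs/3}\Big).$$

**Lemma 4.2.** *Let $x,m\ge0$ and $w=x-m$.*

*(a) If $W\ge m$ and $W>0$, then $\min\{|w|,w^2/W\}\le6(\sqrt x-\sqrt m)^2$.*

*(b) If $\theta>0$ and $m\le2\theta$, then $\theta\,\mathbf 1[w>\theta]\le12(\sqrt x-\sqrt m)^2$.*

*Proof.* We have $(\sqrt x+\sqrt m)^2\le2|w|+4m\le6\max\{|w|,W\}$, which gives (a). For (b), take $W=2\theta$. ∎

We also need a second form of the iteration. For fixed $j,\alpha,t$, put
$$\zeta_i(w)=z^i_{\alpha,t}\sigma_i(w)\quad(1\le i\le j),\qquad\zeta_0(w)=w-\sum_{i=1}^j\zeta_i(w).$$
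Each $\zeta_i$ is 1-Lipschitz and vanishes at $0$. Because $(Q^0_\alpha-F_\alpha)^T\mathbf 1=0$, the iteration (2.6) is equivalent to
$$\pi g^j_{t+1}-F^Tg^j_t=\sum_\alpha\sum_{i=0}^j(Q^i_\alpha-F_\alpha)^T\zeta_i(w^j_{\alpha,t}). \tag{4.1}$$

### 4.2. Deterministic error

We first bound the total amount of smoothing. Define
$$h^j_{\alpha,t}=\Big\|\sqrt{g^j_t}-\sqrt{m^j_{\alpha,t}}\Big\|_{l_\alpha}^2+\Big\|\sqrt{g^j_{t+1}}-\sqrt{m^j_{\alpha,t}}\Big\|_{r_\alpha}^2 .$$

**Lemma 4.3.** *For every stage $j$, we have $0\le g^j_t\le M$ and $\langle\pi,g^j_t\rangle=1$. Moreover,*
$$\big|\sqrt{g^j}\big|_{\mathcal E}\le\tfrac12(3+\ln(ML)),\qquad\sum_{\alpha,t}h^j_{\alpha,t}\le H .$$

*Proof.* We drop the superscript $j$. The proof has four steps.

**Step 1: Level sets.** Fix $t$, write $x=g_t$ and $y=g_{t+1}$, and assume inductively that $0\le x\le M$. For $\lambda>0$, set $i(\alpha,\lambda)=i$ if $1\le i\le j$, $z^i_{\alpha,t}=1$, and $\lambda-m_{\alpha,t}\in(\theta_i,2\theta_i]$. If there is no such $i$, set $i(\alpha,\lambda)=0$.

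The matrix $F_\lambda=\sum_\alpha Q_\alpha^{i(\alpha,\lambda)}$ is nonnegative and has both marginals equal to $\pi$. The iteration (2.6) says that
$$\pi y=\int_0^MF_\lambda^T\mathbf 1[x>\lambda]\,d\lambda .$$
Hence $0\le y\le M$ and $\langle\pi,y\rangle=\langle\pi,x\rangle$.

**Step 2: Truncated energy.** Fix $\theta>0$, and let $T(s)=\min\{s,\theta\}$ and $\Phi(s)=\int_0^sT$. We claim that
$$\langle\pi,\Phi(x)-\Phi(y)\rangle=\int_0^\infty\sum_{u,v}F_\lambda(u,v)\big(\mathbf 1[x(u)>\lambda]-\mathbf 1[y(v)>\lambda]\big)\big(T(\lambda)-T(y(v))\big)\,d\lambda .$$
Indeed, expand the product. The two terms containing $T(\lambda)$ give the left side. By Step 1, the other two give $\mp\langle\pi,yT(y)\rangle$ and cancel.

Every summand is nonnegative, so restricting to $\lambda\le\theta$ gives a lower bound. With $F$ in place of $F_\lambda$, the restricted integral equals $\frac12\mathcal E(Tx,Ty)$.

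Since $F$ and $F_\lambda$ have the same marginals, this replacement affects only the term that involves both $u$ and $v$. Up to sign, the change is
$$\sum_\alpha\sum_{i=0}^j\psi_{\alpha,i}(Tx)^T(Q^i_\alpha-F_\alpha)\,Ty,$$
where $\psi_{\alpha,i}(s)$ is the measure of $\{\lambda\in(0,s):i(\alpha,\lambda)=i\}$. Each $\psi_{\alpha,i}$ is 1-Lipschitz. By (2.3) and (2.1), the change is at most
$$(I+1)\frac\delta2\sum_\alpha\operatorname{Var}_\alpha(Tx,Ty)\le\frac14\mathcal E(Tx,Ty).$$
Thus $\mathcal E(Tx,Ty)\le4\langle\pi,\Phi(x)-\Phi(y)\rangle$. Summing over $t$ and using $0\le\Phi(s)\le\theta s$, we obtain
$$|\min\{g,\theta\}|_{\mathcal E}^2\le4\theta .$$

**Step 3: Square roots.** The seminorm $|\min\{g,\theta\}|_{\mathcal E}$ is also at most $\theta\sqrt L$, because $F$ has total weight one. For $\theta\ge M$ it is at most $2\sqrt M$, because $g\le M$. Now use the identity
$$\sqrt g=\frac14\int_0^\infty\theta^{-3/2}\min\{g,\theta\}\,d\theta,$$
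and split the integral at $1/L$ and $M$. The triangle inequality gives $|\sqrt g|_{\mathcal E}\le\frac14(2+2\ln(ML)+4)$.

**Step 4: Pieces.** Let $c\ge0$ attain $\operatorname{Var}_\alpha(\sqrt x,\sqrt y)$, and let $\omega$ be the total weight of the piece. Then
$$\sqrt\omega\,|\sqrt{m_{\alpha,t}}-c|=\big|\|\sqrt x\|_{l_\alpha}-\|c\|_{l_\alpha}\big|\le\operatorname{Var}_\alpha(\sqrt x,\sqrt y)^{1/2}.$$
Therefore $h_{\alpha,t}\le(1+\sqrt2)^2\operatorname{Var}_\alpha(\sqrt x,\sqrt y)$. Summing and applying (2.1) completes the proof. ∎

By (2.7) and Lemma 4.2(b), the spikes that enter (2.8) have small total mass:
$$\sum_{\alpha,t}z^i_{\alpha,t}\|\sigma_i(w^{i-1}_{\alpha,t})\|_{1,l_\alpha}\le12H. \tag{4.2}$$

The next lemma removes the circularity. It shows that the sketches $Q^i,\dots,Q^I$ have little effect at height $\theta_i$.

**Lemma 4.4.** *For $1\le i\le I$,*
$$\sum_{\alpha,t}\|w^I_{\alpha,t}-w^{i-1}_{\alpha,t}\|_{l_\alpha}^2\lesssim\delta^2\theta_i .$$

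*Proof.* Fix $j\ge1$ and let $d=g^j-g^{j-1}$, so that $d_0=0$. With the functions $\zeta_s$ of stage $j$, equation (4.1) gives
$$\pi d_{t+1}-F^Td_t=\sum_\alpha\sum_{s=0}^j(Q^s_\alpha-F_\alpha)^T\xi_{\alpha,s}+\sum_\alpha z^j_{\alpha,t}(Q^j_\alpha-Q^0_\alpha)^T\sigma_j(w^{j-1}_{\alpha,t}),$$
where $\xi_{\alpha,s}=\zeta_s(w^j_{\alpha,t})-\zeta_s(w^{j-1}_{\alpha,t})$. The vector $w^j_{\alpha,t}-w^{j-1}_{\alpha,t}$ is $d_t$ minus its mean. Hence $\|\xi_{\alpha,s}\|_{l_\alpha}\le\min_c\|d_t-c\|_{l_\alpha}$.

Take the inner product with $d_{t+1}$. The left side becomes
$$\tfrac12\big(\|d_{t+1}\|_\pi^2-\|d_t\|_\pi^2+\mathcal E(d_t,d_{t+1})\big). \tag{4.3}$$
By (2.3) and (2.1), the first sum on the right contributes at most $\frac14\mathcal E(d_t,d_{t+1})$. The second contributes at most
$$2\delta\sum_\alpha z^j_{\alpha,t}\|\sigma_j(w^{j-1}_{\alpha,t})\|_{l_\alpha}\operatorname{Var}_\alpha(d_t,d_{t+1})^{1/2}.$$
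Sum over $t$ and apply Cauchy–Schwarz, (4.2), and $\sigma_j\le\theta_j$. This yields
$$\tfrac14|d|_{\mathcal E}^2\le2\delta\sqrt{12H\theta_j\Lambda}\;|d|_{\mathcal E}.$$
Thus $|g^j-g^{j-1}|_{\mathcal E}\lesssim\delta\sqrt{\theta_j}$. The $\theta_j$ decrease geometrically, so $|g^I-g^{i-1}|_{\mathcal E}\lesssim\delta\sqrt{\theta_i}$. The claim follows from (2.1). ∎

We measure the error by duality. Fix $\tau\le L$ and $f\in\{\pm1\}^V$, and let $f_t=P^{\tau-t}f$. These vectors are defined by the exact chain, do not depend on the sketches, and satisfy $\|f_t\|_\infty\le1$. From now on, sums over $t$ run over $t<\tau$. We write $v_{\alpha,t}=\operatorname{Var}_\alpha(f_t,f_{t+1})$.

**Lemma 4.5.** *Let $W_{\alpha,t}=1+\sum_{j=0}^Im^j_{\alpha,t}$. Then $\sum_{\alpha,t}W_{\alpha,t}v_{\alpha,t}\lesssim1$.*

*Proof.* Since $f_t=Pf_{t+1}$, we have $\mathcal E(f_t,f_{t+1})=\|f_{t+1}\|_\pi^2-\|f_t\|_\pi^2$. Hence $\sum v_{\alpha,t}\le\Lambda$.

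It remains to fix a stage, whose superscript we drop, and to bound $J=\sum m_{\alpha,t}v_{\alpha,t}$. Put
$$J_0=\sum_t\sum_{u,v}F(u,v)\,g_t(u)\,(f_{t+1}(v)-f_t(u))^2 .$$

*We first bound $J$ by $J_0$.* Let $\varphi_t=\sqrt{g_t}\,f_t$. The product rule gives $|\varphi|_{\mathcal E}^2\le2J_0+2|\sqrt g|_{\mathcal E}^2$. On piece $\alpha$, and for $s\in\{t,t+1\}$, write
$$\sqrt{m_{\alpha,t}}\,f_s=\varphi_s+(\sqrt{m_{\alpha,t}}-\sqrt{g_s})f_s .$$
This shows that $m_{\alpha,t}v_{\alpha,t}\le2\operatorname{Var}_\alpha(\varphi_t,\varphi_{t+1})+2h_{\alpha,t}$. By (2.1) and Lemma 4.3,
$$J\lesssim1+J_0. \tag{4.4}$$

*We next bound $J_0$ by $\sqrt J$.* Using $f_t=Pf_{t+1}$ and telescoping,
$$J_0=\sum_t\big(g_t^TFf_{t+1}^2-\langle\pi g_t,f_t^2\rangle\big)\le1+\sum_t\big|\langle\pi g_{t+1}-F^Tg_t,\ f_{t+1}^2\rangle\big|.$$
Insert (4.1), and split each $\zeta_i(w_{\alpha,t})$ according to whether $|w_{\alpha,t}|\le m_{\alpha,t}$. We use Lemma 4.2(a) with $W=m_{\alpha,t}$; pieces with mean zero contribute nothing.

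- The part where $|w_{\alpha,t}|\le m_{\alpha,t}$ has squared $l_\alpha$-norm at most $6m_{\alpha,t}h_{\alpha,t}$. To it we apply (2.3), noting that $\operatorname{Var}_\alpha(f_t^2,f_{t+1}^2)\le4v_{\alpha,t}$.
- The other part has $\|\cdot\|_{1,l_\alpha}$-norm at most $6h_{\alpha,t}$. To it we apply (2.5).

Cauchy–Schwarz then gives
$$J_0\le1+(I+1)\big(\delta\sqrt{24HJ}+12H\big).$$
Together with (4.4), this shows $J\lesssim1+\sqrt J$, and hence $J\lesssim1$. ∎

**Theorem 4.6.** *Define*
$$Y_i(f,\tau)=\sum_{\alpha,t}z^i_{\alpha,t}\,\sigma_i(w^{i-1}_{\alpha,t})^T(\hat F^i_\alpha-F_\alpha)f_{t+1}.$$
*Then*
$$|\langle\pi g^I_\tau-p_\tau,f\rangle|\le\sum_{i=1}^I|Y_i(f,\tau)|+\tilde O(\delta).$$

*Proof.* We have $\langle p_\tau,f\rangle=\langle\pi g^I_0,f_0\rangle$. Telescoping and (4.1) give
$$\langle\pi g^I_\tau-p_\tau,f\rangle=\sum_{i=0}^I\sum_{\alpha,t}\zeta_i(w^I_{\alpha,t})^T(Q^i_\alpha-F_\alpha)f_{t+1}. \tag{4.5}$$

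**Step 1: The term $i=0$.** Write $W=W_{\alpha,t}$. By (2.7), every $i$ with $\theta_i\ge W$ has $z^i_{\alpha,t}=1$. So the part of $[0,M]$ not covered by active layers lies in $[0,2W]$. Also $-W\le w^I_{\alpha,t}\le M$. Therefore
$$|\zeta_0(w^I_{\alpha,t})|\le\min\{|w^I_{\alpha,t}|,2W\}.$$
Lemma 4.2(a) now gives $\|\zeta_0(w^I_{\alpha,t})\|_{l_\alpha}^2\le12Wh^I_{\alpha,t}$. By (2.3) and Lemma 4.5, the term is at most
$$\delta\Big(12H\sum W_{\alpha,t}v_{\alpha,t}\Big)^{1/2}\lesssim\delta .$$

**Step 2: Replacing stage $I$ by stage $i-1$.** Fix $i\ge1$ and let $e_{\alpha,t}=\zeta_i(w^I_{\alpha,t})-\zeta_i(w^{i-1}_{\alpha,t})$. By Lemma 4.4, $\sum\|e_{\alpha,t}\|_{l_\alpha}^2\lesssim\delta^2\theta_i$. We treat two classes of pairs $(\alpha,t)$.

- For pairs with $\theta_i\le W_{\alpha,t}$, use (2.3). Their total contribution is at most
$$\delta\Big(\sum\|e_{\alpha,t}\|_{l_\alpha}^2/\theta_i\Big)^{1/2}\Big(\sum W_{\alpha,t}v_{\alpha,t}\Big)^{1/2}\lesssim\delta^2 .$$
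- For the other pairs, both $m^I_{\alpha,t}$ and $m^{i-1}_{\alpha,t}$ are less than $\theta_i$. The vector $e_{\alpha,t}$ vanishes unless one of the two deviations exceeds $\theta_i$. By Lemma 4.2(b), these supports have total $l_\alpha$-weight at most $24H/\theta_i$. Cauchy–Schwarz gives $\sum\|e_{\alpha,t}\|_{1,l_\alpha}\lesssim\delta$, and (2.5) applies.

Thus replacing $w^I$ by $w^{i-1}$ in the $i$-th term of (4.5) costs $\tilde O(\delta)$.

**Step 3: Removing the correction.** By (2.4) and (4.2), replacing $Q^i_\alpha$ by $\hat F^i_\alpha$ costs at most $12H\delta$. What remains is $Y_i(f,\tau)$. Summing over $i$ proves the theorem. ∎

### 4.3. Probabilistic error

**Lemma 4.7.** *With high probability, each sketch keeps $\tilde O(n/\delta^2)$ edges, and $|Y_i(f,\tau)|\le\delta$ for all $i\le I$, $\tau\le L$, and $f\in\{\pm1\}^V$.*

*Proof.* Condition on $Q^0,\dots,Q^{i-1}$. This fixes $z^i$, $w^{i-1}$, and $c^i$. For an edge $e=(u,v)$ of piece $\alpha$, put $b_e=F_ec^i_\alpha(u)$. By (4.2), $\sum_eb_e\le12H$.

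By (2.2), the expected number of kept edges is at most $O(kn\log N)+12HK=\tilde O(n/\delta^2)$. A Chernoff bound gives the first claim. The same count covers $Q^0$.

Let $\chi_e$ indicate that $e$ is kept. Then $Y_i(f,\tau)=\sum_e(\chi_e/\rho_e-1)a_e$, where
$$a_e=F_e\sum_tz^i_{\alpha,t}\,\sigma_i(w^{i-1}_{\alpha,t}(u))\,f_{t+1}(v).$$
The numbers $a_e$ are fixed by the conditioning, and $|a_e|\le b_e$. Terms with $\rho_e=1$ vanish. The other terms have $\rho_e\ge Kb_e$, so each is at most $1/K$ in absolute value, and their total variance is at most $12H/K$. Lemma 4.1 gives
$$\mathbb P(|Y_i(f,\tau)|>\delta)\le2\exp\big(-K\delta^2/(25H)\big).$$
By (2.9), this allows a union bound over the $2^{n+1}$ sign vectors and over $\tau$ and $i$. ∎

*Proof of Theorem 3.1.* By Lemma 4.3, each $\pi g^I_\tau$ is a probability vector. Take the maximum over $f$ in Theorem 4.6 and apply Lemma 4.7. The $\ell_1$ error with respect to the balanced chain is then $\tilde O(\delta)$, which is at most $\varepsilon/2$ by (2.9).

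Lemma 2.1 adds another $\varepsilon/2$. Moving the mass of $\star$ does not increase the distance to a distribution supported on $[n]$.

Step 1 of the algorithm takes $O(\log^3N)$ passes, and the sketches take $I+1$ more. The space bound follows from Lemma 4.7; the algorithm aborts if that bound is exceeded. All computations take polynomial time. ∎

### 4.4. The lower bound

*Proof of Proposition 3.3.* We reduce from disjointness of sets $A,B\subseteq[m]^2$, which requires $\Omega(m^2)$ bits of randomized communication [13]. The vertices are $d_i,x_i,y_i,u_i$ for $i\in[m]$, together with a sink carrying a self-loop. The edges are as follows.

- Vertex $d_i$ has one edge to $x_i$ and $m-i$ parallel edges to $d_{i+1}$.
- For each $(i,j)$, Alice inserts $x_i\to y_j$ if $(i,j)\in A$, and an edge from $x_i$ to the sink otherwise.
- For each $(i,j)$, Bob inserts $y_j\to u_i$ if $(i,j)\in B$, and an edge from $y_j$ to the sink otherwise.
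- The vertices $u_1,\dots,u_m$ form a directed path that continues to the sink.

A walk from $d_1$ reaches $x_i$ at time $i$ with probability $1/m$. If it continues through $y_j$ to $u_{i'}$, it reaches $u_m$ at time $m+2+i-i'$. Hence $p_L(u_m)=|A\cap B|/m^3$.

An estimate with error below $1/(2m^3)$ therefore decides disjointness. The players can simulate the algorithm with $O(pS)$ bits of communication. ∎

## 5. Related Approaches

*First*, the principle of powering a stored sketch in place of the data comes from [5]. There, one oblivious sketch and a few iterations improve a subspace. Here the number of iterations is unrestricted and the error is measured in $\ell_1$, which leads to several adaptively drawn sketches.

*Second*, the closest spectral results are unit-circle and singular value approximations [1, 2], which are preserved under powering. They control the error in $\ell_2(\pi)$. For a walk started at a vertex $s$, converting that guarantee to $\ell_1$ loses a factor $\pi(s)^{-1/2}$, which is at least $\sqrt n$ for some $s$. The layers avoid this loss by comparing errors only with densities of similar size.

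*Third*, the preprocessing follows known methods. Balancing a chain by gradually reducing its damping is due to Cohen et al. [7]. Sampling within expanders and then repairing the degrees is due to [8], building on [14, 18].

*Fourth*, Lemma 4.3 borrows two devices from the analysis of partial differential equations. They are the truncation estimate of Boccardo and Gallouët [3] and the level-by-level transport of Brenier [4]. Level sets of densities are also central to the work of Lovász and Simonovits [15]. To our knowledge, the iteration (2.6) and its use through Lemma 4.4 are new.

*Finally*, the lower bounds of [6] concern algorithms that output an entire path. The authors of [6] leave the endpoint version open, and Corollary 3.2 gives a multi-pass upper bound for it.

## 6. Conclusions

Layered sketch-power iteration approximates all distributions of an $L$-step directed random walk with polylogarithmically many passes and $\tilde O(n/\varepsilon^2)$ space. For constant error, the space is optimal up to logarithmic factors. Some polynomial dependence on the accuracy is necessary.

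We have not optimized the logarithms or tested the method numerically. It remains to determine the optimal exponent of $1/\varepsilon$ and the exact number of passes. Our proof also does not cover streams with deletions.

## Appendix A. Proofs of Technical Lemmas

*Proof of Lemma 2.2.* We proceed in rounds. Let $G$ be the undirected bipartite graph of the edges not yet assigned to a piece. In one pass and $\tilde O(n)$ words, compute a weighted graph $\tilde G$ whose Laplacian quadratic form is within a factor $2$ of that of $G$. This is spectral sparsification [17], applied to the stream by merge-and-reduce. Degrees and cuts of $G$ and $\tilde G$ then agree within a factor $2$.

Discard isolated vertices, and measure volumes by degrees in $\tilde G$. Start with one cluster, and let $\phi=c/\log N$ for a small constant $c$. By Cheeger's inequality, each cluster $S$ has one of two properties. Either it has a sweep cut of weight at most $\phi$ times the volume of the smaller side, or
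$$\min_a\sum_{v\in S}\deg_{\tilde G}(v)(\varphi(v)-a)^2\le O(\phi^{-2})\,\mathcal E_{\tilde G[S]}(\varphi)\qquad\text{for all }\varphi .$$
Here $\mathcal E_{\tilde G[S]}$ is the Laplacian form of the induced subgraph. Split clusters until the second property holds for all of them. The edges of $G$ inside each final cluster form a new piece.

Each vertex is on the smaller side of a split $O(\log N)$ times. So the edges between clusters carry an $O(\phi\log N)$ fraction of the weight, in $\tilde G$ and hence in $G$. For small $c$, the unassigned weight at least halves. No edge remains after $O(\log N)$ rounds.

The marginals of the new pieces are at most twice the degrees in $\tilde G$. Therefore the pieces of one round contribute $O(\phi^{-2})\mathcal E(x,y)$ to the left side of (2.1). Summing over rounds gives $\Lambda=O(\log^3N)$.

We store the partition of each round. An edge belongs to the first round in which its ends share a cluster. One further pass computes the marginals. ∎

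*Proof of Lemma 2.3.* Drop the index $\alpha$, and let $\gamma=\delta/8$. Apply Lemma 4.1 to
$$\operatorname{diag}(l)^{-1/2}(\hat F-F)\operatorname{diag}(r)^{-1/2},$$
restricted to the supports of $l$ and $r$. By (2.2), each nonzero summand has norm at most $1/k$, and both variance matrices are bounded by $1/k$ times the identity. So the norm is at most $\gamma$ with high probability.

The scalar case of Lemma 4.1 likewise shows that every marginal of $\hat F$ is within a factor $1\pm\gamma$ of the corresponding marginal of $F$. Set
$$a=l-(1-\gamma)\hat F\mathbf 1,\qquad b=r-(1-\gamma)\hat F^T\mathbf 1,\qquad Q=(1-\gamma)\hat F+\frac{ab^T}{\|a\|_1}.$$
Then $0\le a\le2\gamma l$, $0\le b\le2\gamma r$, and $\|a\|_1=\|b\|_1>0$. So $Q$ is nonnegative and has marginals $l,r$.

The matrix $Q-\hat F$ is the difference of two nonnegative matrices, each with marginals at most $2\gamma l$ and $2\gamma r$. This gives (2.4). By Cauchy–Schwarz it also gives $|x^T(Q-\hat F)y|\le4\gamma\|x\|_l\|y\|_r$, and (2.3) follows. ∎

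*Proof of Lemma 2.1.* One pass computes the out-degrees. Let $\eta$ be the largest power of two not exceeding $\varepsilon/(4L)$, and let $A_\kappa=(1+\kappa)\mathrm{Id}-P$.

For $\kappa=1,\frac12,\dots,\eta$ in turn, we compute an approximation $\nu$ of $A_\kappa^{-T}\mathbf 1$ with additive error $N^{-C}$. The entries of $A_\kappa^{-T}\mathbf 1$ lie in $[1/2,n/\kappa]$, and the approximation satisfies $A_\kappa^T\nu\ge\frac12\mathbf 1$. For $\kappa=1$, the Neumann series computes $\nu$ in $O(\log N)$ passes.

*Applying $A_\kappa^{-T}$.* Given $\nu$, let $F=\operatorname{diag}(\nu)P$ and $B=\operatorname{diag}(\nu)A_\kappa$. The row sums of $B$ are nonnegative, and its column sums are at least $1/2$. Hence
$$\|x\|_B^2:=x^TBx\ge\tfrac12\mathcal E(x,x)+\tfrac14\|x\|_2^2 .$$
Apply Lemmas 2.2 and 2.3 to $F$, with $c=0$ and $\delta=1/(8\Lambda)$, and let $Q=\sum_\alpha Q_\alpha$. Then
$$|x^T(F-Q)y|\le\delta\Lambda\sqrt{\mathcal E(x,x)\mathcal E(y,y)}\le\tfrac14\|x\|_B\|y\|_B .$$

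Put $\tilde B=(1+\kappa)\operatorname{diag}(\nu)-Q$. The matrix $\operatorname{diag}(\nu)^{-1}Q$ is stochastic. So $\tilde B^{-T}$ can be applied by a Neumann series in the stored sketch, in polynomial time and without passes.

To solve $B^Tx=b$, iterate $x\leftarrow x+\tilde B^{-T}(b-B^Tx)$, at one pass per iteration. Successive errors $e,e'$ satisfy
$$\tfrac34\|e'\|_B^2\le e'^T\tilde Be'=e^T(F-Q)e'\le\tfrac14\|e\|_B\|e'\|_B .$$
Thus $O(\log N)$ passes give $A_\kappa^{-T}b=\nu x$ to any inverse polynomial accuracy.

*Halving $\kappa$.* We have
$$A_{\kappa/2}^{-T}\mathbf 1=\sum_{s\ge0}(\kappa/2)^s(A_\kappa^{-T})^{s+1}\mathbf 1 .$$
Since $\|A_\kappa^{-T}\|_{1\to1}\le1/\kappa$, the first $O(\log N)$ terms suffice. Each halving therefore costs $O(\log^2N)$ passes, and the total is $O(\log^3N)$.

*Balancing.* Take the final $\nu$, and give each edge out of $u$ the weight $\nu(u)/\deg(u)$. Add an edge $u\to\star$ of weight $\eta\nu(u)$, and an edge $\star\to u$ of weight $(A_\eta^T\nu)(u)\ge1/2$.

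Vertex $u$ now has in-weight and out-weight $(1+\eta)\nu(u)$, and both weights of $\star$ equal $\eta\|\nu\|_1$. Normalize the total weight to one. At each step from $[n]$, the new chain departs from $P$ with probability at most $\eta$. The $\ell_1$ error up to time $L$ is thus at most $2\eta L\le\varepsilon/2$. ∎

## Appendix B. Finite Precision

We explain why words of $O(\log N)$ bits suffice.

*The sketches are stored exactly.* Round each $\nu(u)$ to a multiple of $\deg(u)2^{-b}$, with $b=O(\log N)$ large. Round $\delta$ down, and each $\rho_e$ up, to a power of two. The normalization of $F$ is kept as a separate scalar. All weights, marginals, and rank-one factors are then represented exactly, so the marginal identities hold exactly. The iterations in the proof of Lemma 2.1 are contractions and tolerate inverse polynomial errors.

*Rounding errors in the iteration do not grow.* For fixed switches, one step of (2.6) is nonexpansive in $\|\cdot\|_\pi$. This follows from (4.3) and the sentence after it, with the forcing term absent. Rounding errors therefore accumulate at most additively over the $L$ steps. The computed iterates stay within $N^{-C}$ of the exact iterates having the same switches.

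*The analysis applies to those exact iterates.* Switches computed with threshold $\frac32\theta_i$ satisfy (2.7) and depend only on earlier sketches. Rounding $c^i$ upward preserves the inequality $\rho_e\ge\min\{1,Kb_e\}$ used in Lemma 4.7. Clipping and renormalizing the computed outputs changes them by an inverse polynomial amount.
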